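# Submodular Maximization subject to Knapsack and Matroid Constraints: Deterministic Algorithms with Quasi-polylogarithmic Adaptive Complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Parallel algorithms for constrained submodular maximization replace the steps of the greedy algorithm by a few rounds of random sampling. We show that this speedup does not require randomness. We give deterministic algorithms that make polynomially many value queries in $2^{O((\log\log n)^3)}$ adaptive rounds. For monotone objectives, under a knapsack or a matroid constraint, they achieve the optimal approximation factor $e/(e-1)+\varepsilon$. For non-monotone objectives under a knapsack constraint they achieve $e+\varepsilon$. To our knowledge, no deterministic algorithm with polynomially many queries was known to achieve a constant factor in $n^{1-\Omega(1)}$ rounds, even for a cardinality constraint. The results follow from one primitive, a deterministic parallel simulation of a threshold greedy pass.

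## 1 Introduction

The greedy algorithm for submodular maximization is deterministic and sequential: each choice depends on all the previous ones. Balkanski and Singer (2018) measured this dependence by the *adaptive complexity*, the number of rounds needed when polynomially many value queries can be asked in each round. Polylogarithmically many rounds are now known to suffice for cardinality, matroid and knapsack constraints.

These algorithms rely on randomness. The continuous ones estimate the multilinear extension by sampling. The combinatorial ones, such as the knapsack algorithm of Amanatidis et al. (2021), draw a random sequence of elements and add a prefix of it. In both cases the analysis needs a random batch to behave like the population it comes from.

For explicit objectives such as coverage, limited independence is enough for this purpose (Berger et al., 1994). For a function given by an oracle it is not (Chekuri et al., 2026). The method of conditional expectations does not apply directly either, since the expectations are the very quantities that are estimated by sampling. This leaves a basic question: *can constrained submodular maximization be parallelized without randomness?*

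**Contribution.** We show that it can. For every constant $\varepsilon>0$ we obtain the following deterministic algorithms, each with $2^{O((\log\log n)^3)}$ adaptive rounds.

- A routine, DetSeq, that simulates a threshold greedy pass with $n^{5+o(1)}$ queries. Each selected element nearly clears its threshold when it is added, and no remaining element clears its threshold at the end (Theorem 1). A version for non-monotone functions is a deterministic counterpart of the routine ThreshSeq of Amanatidis et al. (Theorem 2).
- For a knapsack constraint, an $(e+\varepsilon)$-approximation in general and an $(e/(e-1)+\varepsilon)$-approximation for monotone objectives, with $n^{O_\varepsilon(1)}$ queries (Theorem 3).
- For a matroid constraint, and thus for a cardinality constraint, an $(e/(e-1)+\varepsilon)$-approximation for monotone objectives, with $n^{5+o(1)}$ queries (Theorem 4).

The factor $e/(e-1)$ is optimal with polynomially many queries, whatever the number of rounds (Nemhauser and Wolsey, 1978). Our round bound is asymptotically smaller than $2^{(\log n)^\delta}$ for every $\delta>0$, but it is not polylogarithmic. The hidden constants are large.

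| Reference | Objective | Constraint | Approx. | Adaptivity | Deterministic |
|---|---|---|---|---|---|
| Amanatidis et al. (2021) | General | Knapsack | $9.465+\varepsilon$ | $O(\log n)$ | no |
| Ene et al. (2019) | General | Knapsack | $e+\varepsilon$ | $O(\log^2 n)$ | no |
| Chen et al. (2026) | General | Knapsack | $e+\varepsilon$ | $\mathrm{poly}(n)$ | yes |
| **Theorem 3** | General | Knapsack | $e+\varepsilon$ | $2^{O((\log\log n)^3)}$ | yes |
| Chekuri and Quanrud (2019) | Monotone | Knapsack | $\frac{e}{e-1}+\varepsilon$ | $O(\log n)$ | no |
| Sviridenko (2004) | Monotone | Knapsack | $\frac{e}{e-1}$ | $O(n)$ | yes |
| **Theorem 3** | Monotone | Knapsack | $\frac{e}{e-1}+\varepsilon$ | $2^{O((\log\log n)^3)}$ | yes |
| Balkanski et al. (2019b) | Monotone | Matroid | $\frac{e}{e-1}+\varepsilon$ | $O(\log^2 n)$ | no |
| Buchbinder and Feldman (2024a) | Monotone | Matroid | $\frac{e}{e-1}+\varepsilon$ | $\mathrm{poly}(n)$ | yes |
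| **Theorem 4** | Monotone | Matroid | $\frac{e}{e-1}+\varepsilon$ | $2^{O((\log\log n)^3)}$ | yes |

*Table 1: Algorithms with polynomially many value queries, for constant $\varepsilon$.*

**Technical Challenges.** A natural deterministic strategy is to merge small valuable batches into larger ones. However, one batch can destroy most of the value of another without lowering the marginal value of any single element in it. A failed merge then gives no progress of the usual kind, because no element can be discarded.

We therefore maintain a hierarchy of nested partitions. Each level has a small *anchor* set, and the function is nearly additive on the classes of that level once the anchor is contracted. Our main inequality (Lemma 5) says that a set of moderate value can damage a typical class only by lowering the value of the anchors. Anchors are never discarded, so their value is a potential that bounds the number of failed merges.

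To merge $b$ hierarchies we must decide which classes go together. This is itself a greedy problem over a partition matroid, and we solve it recursively. With $b\approx n^{1/4}$ and four levels of merging, each recursive instance has at most $n^{4/5}$ elements. The recursion therefore has depth $O(\log\log n)$.

**Related Work.** Balkanski and Singer (2018) proved that any constant factor needs $\Omega(\log n/\log\log n)$ rounds. For a cardinality constraint, the factor $e/(e-1)+\varepsilon$ was obtained in $O(\log n)$ randomized rounds by Balkanski et al. (2019a), Ene and Nguyen (2019) and Fahrbach et al. (2019). Removing the $\varepsilon$ requires polynomially many rounds (Li et al., 2020). Tran et al. (2024) improved the factor of Amanatidis et al. to $7+\varepsilon$.

The closest work on derandomization is by Adamczyk et al. (2026), following Chekuri et al. (2026). Using Gaussian rounding, they obtain a deterministic one-round $(4+\varepsilon)$-approximation for the *unconstrained* problem. Their distribution replaces a uniformly random subset. Constrained problems call for samples of polynomially small density, and our method is different. Merging colour classes to obtain a deterministic parallel algorithm goes back to the maximal independent set algorithm of Goldberg and Spencer (1989), where all interactions are pairwise.

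Our applications adapt known sequential frameworks. We use descending thresholds (Badanidiyuru and Vondrák, 2014), partial enumeration (Sviridenko, 2004), and greedy with several disjoint solutions (Chen and Kuhnle, 2023; Buchbinder and Feldman, 2024b). For matroids we use the potential function of Buchbinder and Feldman (2024a), which builds on Filmus and Ward (2014).

## 2 Preliminaries

Let $f$ be a submodular function on a ground set $\mathcal N$ of at most $n$ elements, where $n\ge4$. We write $f(A\mid K)=f(A\cup K)-f(K)$, and $f[K]$ for the function $A\mapsto f(A\mid K)$. A *polymatroid* is a monotone submodular function with $f(\emptyset)=0$. Non-negative combinations, restrictions and contractions $f[K]$ of polymatroids are polymatroids. Logarithms have base 2.

**Constraints.** We maximize a non-negative submodular $f$ over the feasible sets, and $\mathrm{OPT}$ is the optimal value. Under a knapsack constraint, $S$ is feasible if $c(S)\le B$ for a non-negative additive cost $c$. Under a matroid constraint, $S$ is feasible if it is independent, and we have an oracle for the rank function $\mathrm{rk}$. A $\beta$-approximation has value at least $\mathrm{OPT}/\beta$.

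**Query and adaptive complexity.** The queries of a round may depend only on the answers from earlier rounds. We count both value and rank queries. Our auxiliary functions are linear combinations of oracle values, so a round of queries to them is one round of oracle queries. We write
$$\Gamma(n,\varepsilon)=2^{O((\log\log n)^3+\log\log n\cdot\log(1/\varepsilon))}.$$
This is $2^{O((\log\log n)^3)}$ whenever $1/\varepsilon\le\mathrm{polylog}(n)$.

**Definition 1.** Given prices $p(x)>0$, a sequence $S=(x_1,\dots,x_k)$ is *$\varepsilon$-greedy* if $f(x_i\mid\{x_1,\dots,x_{i-1}\})\ge(1-\varepsilon)p(x_i)$ for all $i$. An element $x$ is *good* for $S$ if $f(x\mid S)\ge p(x)$. The instance has *spread* $\rho\ge2$ if $\max_xf(x\mid\emptyset)\le\rho\min_xp(x)$.

**Useful properties.** For a polymatroid $f$, define
$$I_f(A;W\mid K)=f(A\mid K)-f(A\mid K\cup W).$$
We omit $f$ when it is clear, and $K$ when it is empty. The first lemma follows directly from the definitions.

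**Lemma 1.** The quantity $I(A;W\mid K)$ is symmetric in $A$ and $W$, is non-decreasing in both, and lies in $[0,f(W)]$. Moreover,
$$I(A\cup A';W\mid K)=I(A';W\mid K)+I(A;W\mid K\cup A').$$

**Lemma 2** (Buchbinder et al., 2014). If $f$ is non-negative and submodular, and a random set $X$ contains each element with probability at most $q$, then $\mathbb E f(X)\ge(1-q)f(\emptyset)$.

**Lemma 3** (Greene and Magnanti, 1975). Let $S,S'$ be bases of a matroid and let $S_1,\dots,S_q$ partition $S$. There is a partition $S'_1,\dots,S'_q$ of $S'$ such that every $(S\setminus S_j)\cup S'_j$ is a base.

## 3 Deterministic Threshold Sequences

Given a polymatroid, prices and a precision $\varepsilon$, the routine DetSeq returns an $\varepsilon$-greedy sequence for which no element is good. We build it in three steps. Section 3.1 shows that DetSeq yields a greedy algorithm for matroids. Section 3.2 uses that algorithm on smaller ground sets to construct hierarchies. Section 3.3 uses the hierarchies to implement DetSeq, which closes the recursion.

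### 3.1 MatGreedy: From sequences to bases

**Lemma 4.** Let $g$ be a polymatroid on the $k$ elements of a matroid, and let $\delta\in(0,1/10]$. There is a deterministic routine, MatGreedy, that returns a base $A$ such that
$$\sum_{x\in T}g(x\mid A)\le(1+5\delta)\,g(A)\qquad\text{for every independent }T.$$
It makes $O(\delta^{-1}\log(k/\delta))$ successive calls to DetSeq, each with at most $k$ elements, precision $\delta/5$ and spread 2. It uses $O(1)$ further rounds of $O(k)$ queries per call.

*Proof.* Delete the loops and let $\mu=\max_xg(x)$. If $\mu=0$, any base works. Otherwise start with $A=\emptyset$ and process the thresholds $\tau=\mu,(1-\delta)\mu,\dots$, ending with the first one that is at most $\delta\mu/k$.

At threshold $\tau$, run DetSeq on the elements not spanned by $A$, with function $g[A]+4\tau\,\mathrm{rk}[A]$ and all prices equal to $5\tau$. Append the result to $A$. After the last threshold, extend $A$ to a base by querying the ranks of $A$ together with each prefix of the ground set.

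Inductively, unspanned elements have $g(x\mid A)\le2\tau$ when threshold $\tau$ starts. A selected element has combined marginal at least $(5-\delta)\tau$. Hence it increases the rank and has $g$-marginal at least $(1-\delta)\tau$. After the call, every unspanned element has $g(x\mid A)<\tau$, which maintains the invariant.

Order $T$ as $t_1,t_2,\dots$ by decreasing marginal with respect to the final $A$. Suppose $g(t_i\mid A)$ is at least the last threshold, and let $\tau$ be the largest threshold not exceeding it. After threshold $\tau$, the elements $t_1,\dots,t_i$ were all spanned, so at least $i$ elements had been selected. The $i$-th selected element therefore contributed at least $(1-\delta)\tau\ge(1-\delta)^2g(t_i\mid A)$.

The other elements of $T$ have total marginal at most $\delta\mu\le\delta g(A)/(1-\delta)$. Finally, $(1-\delta)^{-2}+\delta/(1-\delta)\le1+5\delta$. ∎

### 3.2 Label: Replacing the random sample

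A *labeling* of a set $U$ is a map $h:U\to\{0,1\}^r$. For $u\in\{0,1\}^j$ with $j\le r$, the *class* $T_u$ consists of the elements whose label starts with $u$. The classes of level $j$ partition $U$, and some may be empty. The *defect* of level $j$ is
$$D_j(f,h)=\sum_{x\in U}f(x)-\sum_{u\in\{0,1\}^j}f(T_u).$$
It is linear in $f$ and non-negative for polymatroids. We write $u\oplus s$ for the bitwise sum modulo 2 of $u$ and the first $|u|$ bits of $s$.

The next lemma bounds the damage that arbitrary sets $W_u$ do to randomly shifted classes. The random shift is used only in the analysis.

**Lemma 5 (Stability).** Let $f$ be a polymatroid whose ground set contains $U$, let $h$ be a labeling of $U$, and let $0\le a\le j\le r$. Fix sets $K_a\supseteq\dots\supseteq K_j$ and sets $W_u$ for $u\in\{0,1\}^j$. Let $s$ be uniform among the strings in $\{0,1\}^r$ whose first $a$ bits are zero. Then
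$$
\begin{aligned}
\mathbb E\sum_uI(T_{u\oplus s};W_u\mid K_j)\le{}&2^{a-j}\sum_uI(U;W_u\mid K_a)+\sum_{m=a}^{j-1}D_m(f[K_m],h)\\
&+2^{-j}\sum_u\sum_{m=a}^{j-1}2^{m+1}I(K_m;W_u\mid K_{m+1}).
\end{aligned}
$$

*Proof.* Let $v_m(u)$ be the first $m$ bits of $u\oplus s$, and set
$$E_m=2^{m-j}\,\mathbb E\sum_uI(T_{v_m(u)};W_u\mid K_m).$$
The left side of the claim is $E_j$. By Lemma 1, $E_a$ is at most the first term on the right. It remains to bound $E_{m+1}-E_m$ for $a\le m<j$.

Fix $v\in\{0,1\}^m$, a bit $z$ and a set $W$. Since $K_{m+1}\subseteq K_m$, Lemma 1 gives
$$I(T_{vz};W\mid K_{m+1})\le I(K_m;W\mid K_{m+1})+I(T_{vz};W\mid K_m).\tag{1}$$
Let $d(v)=\sum_{x\in T_v}f(x\mid K_m)-f(T_v\mid K_m)$. Subadditivity of $f[K_m]$ and of $f[K_m\cup W]$ gives
$$\sum_{z\in\{0,1\}}I(T_{vz};W\mid K_m)\le\sum_{x\in T_v}f(x\mid K_m)-f(T_v\mid K_m\cup W)=d(v)+I(T_v;W\mid K_m).\tag{2}$$
Bit $m+1$ of $s$ is uniform given the earlier bits. Average (1) over this bit and apply (2), with $v=v_m(u)$ and $W=W_u$. Then multiply by $2^{m+1-j}$ and sum over $u$. For every $s$, each $v$ equals $v_m(u)$ for exactly $2^{j-m}$ strings $u$. Hence
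$$E_{m+1}\le2^{m+1-j}\sum_uI(K_m;W_u\mid K_{m+1})+D_m(f[K_m],h)+E_m.$$
Summing over $m$ proves the lemma. ∎

We now describe the routine Label. For the values of $n$ and $\varepsilon$ in the calling instance of DetSeq, set
$$R=3\lceil\log n\rceil,\qquad\eta=\frac{\varepsilon}{512R^6},\qquad L_t=\Big(\frac{10R^2}{\eta^2}\Big)^t,\qquad\varepsilon_t=2(R^t-1)\eta.$$
Fix also an integer $b\ge1$ and let $\lambda=\lceil\log(b/\eta)\rceil$.

The input consists of a height $t\le4$, a set $U$ of $b^t$ elements, levels $0\le a\le r<R$, and polymatroids $f_a,\dots,f_r$ on $U$ with $\sum_jf_j(x)\le1$ for all $x$. The goal is a labeling $h$ and *anchors* $J_a,\dots,J_r\subseteq U$ such that
$$|J_j|\le L_t|U|2^{-j}\ \text{ for all }j,\qquad\sum_{j=a}^rD_j(f_j[J_j],h)\le\varepsilon_t|U|.\tag{3}$$

**Two simple cases.** If $t=0$, the zero label and empty anchors satisfy (3).

Next suppose $r>r_t:=\lceil\log(2L_t|U|)\rceil$. We solve the instance with levels $\min\{a,r_t\},\dots,r_t$, whose last function is the sum of the given $f_j$ with $j\ge r_t$. By (3), its last anchor has size at most $1/2$ and is thus empty. We pad the labels with zeros and set $J_j=\emptyset$ for $j\ge r_t$. By linearity of the defect, (3) holds for the original instance. This truncation does not increase $r-a$.

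**The main case.** We may now assume $t\ge1$ and $r\le r_t$. Split $U$ into equal parts $U^1,\dots,U^b$ and let $a'=\max\{0,a-\lambda\}$. Below, $i$ ranges over $[b]$, $j$ over $a,\dots,r$, and $m$ over $a',\dots,r$. Each part keeps its own anchors $K^i_m$.

Suppose the parts have labelings $h^i$ with classes $T^i_u$. An *option* is a pair $(i,s)$, where $s\in\{0,1\}^r$ has its first $a'$ bits zero. For a set $A$ of options, define
$$\Psi(A)=\sum_j\sum_{u\in\{0,1\}^j}f_j\Big(\bigcup_{(i,s)\in A}T^i_{u\oplus s}\ \Big|\ J_j\Big).$$
This is a polymatroid, since a polymatroid evaluated on unions of fixed sets is a polymatroid. We measure the damage that a set $T$ does to the anchors of the parts by
$$\Delta_j(T)=\sum_i\sum_{m=a'}^{j-1}2^{m+1}I_{f_j}(K^i_m;T\mid K^i_{m+1}\cup J_j).$$

> **Algorithm 1: Label (main case)**
>
> 1. Set $K^i_m=U^i$ if $m=0$, and $K^i_m=\emptyset$ otherwise. Set $J_j=\bigcup_iK^i_j$.
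> 2. Let $g=\sum_jf_j[J_j]$. For all $i$ in parallel, call Label at height $t-1$ on $U^i$, with levels $a',\dots,r$ and functions $\frac1Rg[K^i_m]$. Let $h^i$ and $Z^i_m$ be the labeling and anchors returned.
> 3. *Marginal condition.* Test whether
> $$\sum_{i,m}\sum_{x\in U^i}\big(g(x\mid K^i_m)-g(x\mid K^i_m\cup Z^i_m)\big)>R\eta|U|.$$
> If so, add $Z^i_m\cup\dots\cup Z^i_r$ to every $K^i_m$, then add $\bigcup_iK^i_j$ to every $J_j$, and go to step 2.
> 4. Run MatGreedy on $\Psi$ with $\delta=\eta/5$, for the partition matroid that allows one option per part. Let $A=\{(i,s_i):i\in[b]\}$ be the result. Set $h(x)=h^i(x)\oplus s_i$ for $x\in U^i$, and let $T_u$ be the classes of $h$.
> 5. *Anchor condition.* Test whether some $j$ satisfies
> $$2^{-j}\sum_{u\in\{0,1\}^j}\Delta_j(T_u)>\eta|U|/R.$$
> If so, take one such $j$ and a string $u\in\{0,1\}^j$ maximizing $\Delta_j(T_u)/\omega(u)$, where $\omega(u)=1+2^j|T_u|/|U|$. Add $T_u$ to $J_j$ and go to step 2.
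> 6. Return $h$ and $J_a,\dots,J_r$.

The sets $K^i_m$ and $J_j$ only grow. Throughout the run, $K^i_{a'}\supseteq\dots\supseteq K^i_r$ and $K^i_j\subseteq J_j$. There are at most $R$ levels, so the inputs in step 2 are valid.

**Lemma 6.** Label executes step 2 at most $L_t$ times, and its output satisfies (3).

*Proof.* We use induction on $t$ and write $L'=L_{t-1}$. The proof consists of two claims.

**Claim 1.** The bounds on the number of iterations and on $|J_j|$ hold.

*Proof of Claim 1.* The quantity $\sum_{i,m}\sum_{x\in U^i}g(x\mid K^i_m)$ lies in $[0,R|U|]$ and never increases. It drops by more than $R\eta|U|$ whenever the marginal condition is triggered, so this happens at most $1/\eta$ times. Each time, $K^i_m$ gains at most $2L'|U^i|2^{-m}$ elements. Thus
$$|K^i_m|\le(2L'/\eta)\,|U^i|\,2^{-m}.\tag{4}$$
For $m=0$ this holds trivially, since $K^i_0=U^i$.

For the anchor condition, consider the non-negative potential
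$$\Phi=\sum_j\sum_i\sum_{m=a'}^{j-1}2^{m+1}f_j(K^i_m\mid K^i_{m+1}\cup J_j).$$
Enlarging the conditioning sets cannot increase $\Phi$. Adding one element to $K^i_m$ increases it by at most $2^{m+1}$, because $\sum_jf_j(x)\le1$. By (4), the initial value of $\Phi$ and all its increases total at most $4RL'|U|/\eta$.

Adding $T_u$ to $J_j$ decreases $\Phi$ by exactly $\Delta_j(T_u)$. The average of $\omega$ over $\{0,1\}^j$ is 2, so the chosen string satisfies $\Delta_j(T_u)\ge\omega(u)\eta|U|/(2R)$. The values $\omega(u)$ of all chosen strings therefore sum to at most $8R^2L'/\eta^2$.

Since $\omega(u)\ge1$, there are at most $1+1/\eta+8R^2L'/\eta^2\le L_t$ iterations. Since $|T_u|\le\omega(u)|U|2^{-j}$, we also get
$$|J_j|\le(2L'/\eta+8R^2L'/\eta^2)|U|2^{-j}\le L_t|U|2^{-j}.\qquad\square$$

**Claim 2.** The total defect of the output is at most $\varepsilon_t|U|$.

*Proof of Claim 2.* Consider the last iteration and write $\tilde f_j=f_j[J_j]$. The recursive calls give
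$$\sum_{i,m}D_m(g[K^i_m\cup Z^i_m],h^i)\le R\varepsilon_{t-1}|U|.$$
Removing $Z^i_m$ from the conditioning cannot decrease the value of a class. Since the marginal condition was not triggered,
$$\sum_{i,m}D_m(g[K^i_m],h^i)\le R(\varepsilon_{t-1}+\eta)|U|.\tag{5}$$

We have $T_u=\bigcup_iT^i_{u\oplus s_i}$, so $\Psi(A)=\sum_j\sum_u\tilde f_j(T_u)\le|U|$. By Lemma 4, every admissible shift $s$ satisfies
$$\sum_i\Psi((i,s)\mid A)\le\Psi(A)+\eta|U|.$$
On the other hand, by the definition of $\Psi$,
$$\Psi((i,s)\mid A)=\sum_j\Big(\sum_{x\in U^i}\tilde f_j(x)-D_j(\tilde f_j,h^i)-\sum_uI_{\tilde f_j}(T^i_{u\oplus s};T_u)\Big).$$
Combining the two and averaging over a uniform admissible $s$ gives
$$\sum_jD_j(\tilde f_j,h)\le\eta|U|+\sum_{i,j}\Big(D_j(\tilde f_j,h^i)+\mathbb E\sum_uI_{\tilde f_j}(T^i_{u\oplus s};T_u)\Big).\tag{6}$$

For each $i$ and $j$, apply Lemma 5 to $\tilde f_j$ and $h^i$, with anchors $K^i_{a'},\dots,K^i_j$ and sets $W_u=T_u$. These sets do not depend on $s$. Also, $K^i_j\subseteq J_j$, so conditioning $\tilde f_j$ on $K^i_j$ changes nothing. Three kinds of terms arise in (6).

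- *The defects.* Together with the terms $D_j(\tilde f_j,h^i)$, they sum to $\sum_{i,j}\sum_{m=a'}^jD_m(\tilde f_j[K^i_m],h^i)$. By linearity and non-negativity, this is at most the left side of (5).
- *The damage to the anchors.* These terms sum to $\sum_j2^{-j}\sum_u\Delta_j(T_u)$. This is at most $\eta|U|$, since the anchor condition was not triggered.
- *The terms at level $a'$.* If $a'=0$ they vanish, because $K^i_0=U^i$. Otherwise $a'=a-\lambda$, and they sum to at most $b\,2^{-\lambda}\sum_j\sum_u\tilde f_j(T_u)\le\eta|U|$.

The total defect is thus at most $(R\varepsilon_{t-1}+(R+3)\eta)|U|$. Since $R\ge5$, this is at most $\varepsilon_t|U|$. $\square$

The two claims prove the lemma. ∎

It remains to check that the instances in step 4 are small. Near the root only a few bits of the labels are shifted, and near the leaves the labels are short. Put $P=R/\varepsilon$, so that $1/\eta$ and $L_4$ are $P^{O(1)}$.

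**Lemma 7.** Consider a call to Label with $t=4$ and $a=r$. Every resulting instance of MatGreedy has at most $4L_2b^3$ elements. Suppose each of its calls to DetSeq uses at most $H$ rounds and at most $Q$ queries, where $Q\ge4L_2b^3$. Then Label uses $P^{O(1)}H$ rounds and $P^{O(1)}b^4Q$ queries.

*Proof.* There are $b\,2^{r-a'}$ options. At height 4 we have $r-a'\le\lambda$, and at height 3 we have $r-a'\le2\lambda$. In both cases $2^{r-a'}\le4b^2/\eta^2\le4L_2b^2$. At height $t\le2$, truncation gives $2^r\le4L_tb^t\le4L_2b^2$.

Every call has $P^{O(1)}$ iterations. Each iteration runs $b$ calls of the next height in parallel and then at most $P^{O(1)}$ calls to DetSeq. There are four heights, so the round bound follows. It also follows that there are at most $P^{O(1)}b^{4-t}$ calls at height $t$ in total.

In such a call, one value of an input function costs $R^{O(1)}$ queries to the original function. Since $2^r\le4L_tb^t$, one value of $\Psi$ costs $P^{O(1)}b^t$ queries, and the two tests cost $P^{O(1)}b^{t+1}$. Multiplying by the number of calls gives the query bound. ∎

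### 3.3 DetSeq: The algorithm

Fix an absolute constant $C_0$ such that $n>P^{C_0}$ implies $32L_4\le n^{1/20}$. If $n\le P^{C_0}$, DetSeq simply adds good elements one at a time. From now on, assume $n>P^{C_0}$.

Let $g$ be a polymatroid on $X\subseteq\mathcal N$ with $g(x)\le1$ for all $x$, and let $r<R$. Put $b=\lceil|X|^{1/4}\rceil$ and pad $X$ with null elements to size $b^4\le16|X|$. Call Label at height 4 with the single level $r$. With $L=16L_4$, this gives a labeling $h$ of $X$ and a set $K\subseteq X$ such that
$$|K|\le L|X|2^{-r},\qquad D_r(g[K],h)\le\frac{\varepsilon|X|}{16R^2}.\tag{7}$$
By Lemma 7, all recursive calls to DetSeq have at most $32L_2n^{3/4}\le n^{4/5}$ elements.

**Lemma 8.** Let $f$ be a polymatroid on $X$ with $f(x)\le1$ for all $x$, and let the prices lie in $[1/2,1]$. With $P^{O(1)}$ calls of the form (7), we can find an $\varepsilon$-greedy sequence for which at most half of $X$ is good. Each call is followed by $O(1)$ rounds of $O(|X|)$ queries.

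*Proof.* Start with $S$ empty and put $\theta_r=1-\varepsilon+\varepsilon r/R$. Define
$$B_r(K)=\{x\in X:f(x\mid S\cup K)<\theta_rp(x)\}.$$
Call $K$ an *$r$-witness* if $|K|\le L|X|2^{-r}$ and $|B_r(K)|\ge(1-\frac r{2R})|X|$. A witness remains one when $S$ grows.

The set $X$ is a 0-witness. An $(R-1)$-witness is empty, because $Ln<2^{R-1}$. Once we have one, at least half of $X$ is not good and we stop.

Given an $r$-witness $K$ with $r<R-1$, apply (7) to $f[S]$ at level $r+1$, obtaining $h$ and $K'$. If $K'$ is an $(r+1)$-witness, continue with it. Otherwise the set $Y=B_r(K)\setminus B_{r+1}(K')$ has at least $|X|/(2R)$ elements.

In that case, order each class of $h$. Let $w(x)$ be the marginal of $x$ with respect to $S\cup K'$ and the earlier elements of its class. The differences $f(x\mid S\cup K')-w(x)$ are non-negative and sum to the defect. By (7), at most $|X|/(4R)$ of them exceed $\varepsilon/(4R)$. Delete those elements from $Y$. At least $|X|/(4R)$ elements remain, and each satisfies
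$$w(x)\ge\theta_{r+1}p(x)-\frac\varepsilon{4R}\ge\theta_rp(x)+\frac\varepsilon{4R}.$$

Let $A$ be the largest intersection of $Y$ with a class, and append $A$ to $S$ in the order of that class. By submodularity each appended $x$ has marginal at least $w(x)$, so the sequence remains $\varepsilon$-greedy. Writing $S$ for the sequence before this step, the symmetry in Lemma 1 gives
$$
\begin{aligned}
f(K\mid S)-f(K\mid S\cup A)&=f(A\mid S)-f(A\mid S\cup K)\\
&\ge\sum_{x\in A}\big(w(x)-\theta_rp(x)\big)\ \ge\ \frac{\varepsilon|A|}{4R}\ \ge\ \frac{\varepsilon|X|2^{-r}}{32R^2}.
\end{aligned}
$$
We then repeat with the same $K$. Since $0\le f(K\mid S)\le L|X|2^{-r}$, at most $32R^2L/\varepsilon$ appending steps occur before we find an $(r+1)$-witness. ∎

**Theorem 1.** Given a polymatroid on at most $n$ elements, prices of spread $\rho$, and $\varepsilon\in(0,1/2]$, DetSeq deterministically returns an $\varepsilon$-greedy sequence for which no element is good. It uses $\Gamma(n,\varepsilon)\log\rho$ rounds and $n^5\,\Gamma(n,\varepsilon)\log\rho$ queries.

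*Proof.* We use induction on $n$. The case $n\le P^{C_0}$ takes at most $n+1$ rounds and $(n+1)^2$ queries.

Otherwise we work in phases. A phase starts by fixing $\mu$, the largest marginal of a good element. Let $X$ be the set of good elements with marginal at least $\mu/2$. Apply Lemma 8 on $X$ to the function $\frac1\mu f[S]$, with prices $\frac1\mu\max\{p(x),\mu/2\}$. Append the result to $S$ and recompute $X$. Each application at least halves $X$, so $X$ is empty after $O(\log n)$ applications, and the phase ends.

The value of $\mu$ at least halves from one phase to the next. Hence no good element remains after $O(\log\rho)$ phases.

For the complexity, the recursive calls have at most $n^{4/5}$ elements, spread 2 and precision $\eta/25\ge\varepsilon/R^{12}$. Suppose each uses at most $H$ rounds and $(n^{4/5})^5H$ queries. By Lemmas 7 and 8, and since $b^4\le16n$, the present call uses
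$$P^{O(1)}H\log\rho\ \text{ rounds}\qquad\text{and}\qquad n^5P^{O(1)}H\log\rho\ \text{ queries}.$$
The recursion has depth $d=O(\log\log n)$, and the precision never falls below $\varepsilon/R^{12d}$. Each level of the recursion, including the base case, thus contributes a factor of at most $(R^{12d+1}/\varepsilon)^{O(1)}$. The product of these factors is
$$2^{O(d^2\log R+d\log(1/\varepsilon))}=\Gamma(n,\varepsilon).\qquad∎$$

## 4 Variants and Implications

One consequence of Theorem 1 is immediate. Apply it to the sum of the rank functions of $k$ matroids, with all prices $k$ and $\varepsilon=1/(2k)$. The result is a maximal common independent set, found deterministically in $\Gamma(n,1/(2k))$ rounds.

We now remove the monotonicity assumption and then derive the approximation algorithms.

### 4.1 Non-Monotone Submodular Functions

Adding a modular function makes any submodular function monotone, but the term required may be far larger than the prices. We first use DetSeq on a complemented function to find a large set on which a small term suffices. The resulting guarantee mirrors that of ThreshSeq (Amanatidis et al., 2021).

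**Theorem 2.** Let $f$ be non-negative and submodular, let the spread be $\rho\le\mathrm{poly}(n)$, and let $\varepsilon\in(0,1/2]$. We can deterministically find an $\varepsilon$-greedy sequence $S$ such that
$$\sum_{x\text{ good}}f(x\mid S)\le\varepsilon f(S),$$
using $\Gamma(n,\varepsilon)$ rounds and $n^5\,\Gamma(n,\varepsilon)$ queries.

*Proof.* Start with $S$ empty and let $\sigma$ denote the sum in the statement. Put $\beta=\lceil\log\rho\rceil+1$ and $\Lambda=8\beta/\varepsilon$. While $\sigma>\varepsilon f(S)$, do the following.

The marginals of the good elements are covered by $\beta$ intervals of the form $(\mu/2,\mu]$. Choose the interval that contributes most to $\sigma$, and let $X$ be its set of good elements. Then $\mu|X|\ge\sigma/\beta$. For $Z\subseteq X$, define
$$\varphi(Z)=f(S\cup(X\setminus Z))-f(S\cup X)+\mu|Z|.$$
This is a polymatroid, since $f(x\mid S)\le\mu$ on $X$. By non-negativity of $f$,
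$$\varphi(Z)\le f(S)+\mu|X|\le\Lambda\mu|X|/4.$$

Run DetSeq on $\varphi$ with all prices $\Lambda\mu$ and precision $1/2$. The spread is at most $n$. The output $Z$ satisfies $\varphi(Z)\ge\Lambda\mu|Z|/2$, so $X'=X\setminus Z$ contains at least half of $X$. No element of $X'$ is good for $\varphi$, which implies
$$f\big(x\mid S\cup(X'\setminus\{x\})\big)>-\Lambda\mu\qquad\text{for all }x\in X'.$$
Consequently $\psi(T)=f(T\mid S)+\Lambda\mu|T|$ is a polymatroid on $X'$.

Let $p'(x)=\max\{p(x),\mu/4\}$. Run DetSeq on $\psi$ with prices $p'(x)+\Lambda\mu$ and precision $\varepsilon/(1+4\Lambda)$, and append the output to $S$. This call has spread 2. Since $\Lambda\mu\le4\Lambda p'(x)$, each appended element has $f$-marginal at least $(1-\varepsilon)p'(x)$.

Afterwards every element of $X'$ either is not good or has marginal below $\mu/4$. So $\sigma$ has dropped by at least $\mu|X'|/4\ge\sigma/(8\beta)$. Initially $\sigma\le n\rho\min_xp(x)$, and $\sigma<\min_xp(x)$ forces $\sigma=0$. Thus there are $O(\beta\log(n\rho))$ iterations, and Theorem 1 gives the bounds. ∎

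### 4.2 Knapsack Constraints

Assume that $1/\varepsilon$ is a constant integer, at least 10. We first reduce to the case of small costs.

Let $O^*$ be optimal. In parallel, we try every feasible set $G$ with at most $\varepsilon^{-4}$ elements, and we keep each $G$ as a candidate solution. If $|O^*|\le\varepsilon^{-4}$ we are done. Otherwise, consider the guess $G$ formed by the first $\varepsilon^{-4}$ elements of $O^*$ in greedy order. Every $x\in O^*\setminus G$ has $f(x\mid G)\le\varepsilon^4\mathrm{OPT}$.

Put $B'=B-c(G)$, and keep only the elements outside $G$ of cost at most $\varepsilon^3B'$. This discards at most $\varepsilon^{-3}$ elements of $O^*\setminus G$. Let $O$ be the set of its remaining elements. Replace $f$ by $f(G\cup\cdot)$, and replace $c(x)$ by $c(x)/B'+\varepsilon^3/n$, where $0/0=0$. In the new instance,
$$\varepsilon^3/n\le c(x)\le2\varepsilon^3,\qquad c(O)\le1+\varepsilon,\qquad(1-\varepsilon)\mathrm{OPT}\le f(O)\le\mathrm{OPT}.$$
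Every set of new cost at most 1 is feasible together with $G$, and so has value at most $\mathrm{OPT}$. Let $m=\varepsilon^{-2}$.

**Lemma 9.** Given $S$ with $c(S)\le1-1/m$, we can find disjoint sets $A_1,\dots,A_m$, each of cost at most $1/m$, such that
$$\sum_if(A_i\mid S)\ge f(O\mid S)-O(\varepsilon)\mathrm{OPT}.$$
This takes $O_\varepsilon(\log n)$ applications of Theorem 2.

*Proof.* Let $v=\max_xf(x\mid S)\le\mathrm{OPT}$. If $v\le0$, empty sets suffice. Otherwise put $\tau_k=(1-\varepsilon)^k\cdot2nv/\varepsilon^3$, and let $H$ be the first index with $\tau_H\le\varepsilon v$. Every element satisfies $f(x\mid S)<\tau_0c(x)$.

All sets $A_i$ start empty and *open*. For $k=1,\dots,H$, and for each open $A_i$ in turn, apply Theorem 2 to $f(S\cup A_i\cup\cdot)$ on the unused elements, with prices $\tau_kc(x)$ and precision $\varepsilon/H$. Append the resulting elements to $A_i$ in order. As soon as $c(A_i)>(1-2\varepsilon)/m$, close $A_i$ and ignore the rest of the sequence. This keeps $c(A_i)\le1/m$. Stop early as soon as $(1-\varepsilon)m$ sets are closed.

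Let $A=\bigcup_iA_i$, and let $w(x)\ge0$ be the marginal of $x$ when it was appended. Then $w(A)=\sum_if(A_i\mid S)$. Set $\kappa=k-1$ if we stop early during threshold $k$, and $\kappa=H$ otherwise.

Fix a set $A_i$ that is open at the end. Its sequences for $k\le\kappa$ were appended in full. The elements left good by those calls therefore have total marginal at most $\varepsilon\mathrm{OPT}$. Consider any other element $x$.

- If $x$ was appended to some set at threshold $k$, then $f(x\mid S\cup A_i)\le\tau_{k-1}c(x)\le w(x)/(1-\varepsilon)^2$.
- If $x$ was never appended, then $f(x\mid S\cup A_i)\le\tau_\kappa c(x)$.

Hence
$$f(O\mid S\cup A_i)\le\varepsilon\mathrm{OPT}+\frac{w(A\cap O)}{(1-\varepsilon)^2}+\tau_\kappa c(O\setminus A).$$
If $\kappa=H$, the last term is at most $2\varepsilon\mathrm{OPT}$. Otherwise $c(A)\ge1-3\varepsilon$, so $c(O\setminus A)\le c(A\setminus O)+4\varepsilon$. Every $x\in A$ then has $w(x)\ge(1-\varepsilon)^2\tau_\kappa c(x)$, so the last term is at most $w(A\setminus O)/(1-\varepsilon)^2+O(\varepsilon)w(A)$. In both cases,
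$$f(O\cup S\cup A_i)-f(S\cup A_i)\le(1+O(\varepsilon))w(A)+3\varepsilon\mathrm{OPT}.$$

Average this over the open sets, of which there are at least $1/\varepsilon$. They are disjoint, so by Lemma 2 the average of $f(O\cup S\cup A_i)$ is at least $(1-\varepsilon)f(O\cup S)$. The average of $f(S\cup A_i)$ is at most $f(S)+\varepsilon w(A)$. Since $f(O\cup S)\le2\,\mathrm{OPT}$, the lemma follows. ∎

**Theorem 3.** For every constant $\varepsilon>0$, non-negative submodular maximization subject to a knapsack constraint has a deterministic $(e+\varepsilon)$-approximation algorithm with $2^{O((\log\log n)^3)}$ rounds and $n^{O_\varepsilon(1)}$ queries. For monotone objectives, the factor is $e/(e-1)+\varepsilon$.

*Proof.* For each guess $G$, build a tree of depth $m$ with root $\emptyset$. The children of a node $S$ are the sets $S\cup A_i$ given by Lemma 9. Nodes of equal depth are processed in parallel. The tree has constant size, and every leaf has cost at most 1. Return the best solution found.

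For the analysis, take the correct guess and let $S_0,\dots,S_m$ be a uniformly random path from the root. By Lemma 9,
$$\mathbb Ef(S_{t+1})\ge\Big(1-\frac1m\Big)\mathbb Ef(S_t)+\frac1m\,\mathbb Ef(O\cup S_t)-\frac{O(\varepsilon)}m\mathrm{OPT}.$$
If $f$ is monotone, then $f(O\cup S_t)\ge f(O)$, and so $\mathbb Ef(S_m)\ge(1-1/e-O(\varepsilon))\mathrm{OPT}$.

In general, the sets $A_i$ at each node are disjoint, so each element lies in $S_t$ with probability at most $1-(1-1/m)^t$. Lemma 2 gives $\mathbb Ef(O\cup S_t)\ge(1-1/m)^tf(O)$. Unrolling the recurrence,
$$\mathbb Ef(S_m)\ge(1-1/m)^{m-1}f(O)-O(\varepsilon)\mathrm{OPT}\ge(1/e-O(\varepsilon))\mathrm{OPT}.$$
The best leaf is at least as good as the average leaf. Rescaling $\varepsilon$ completes the proof. ∎

### 4.3 Matroid Constraints

We use the auxiliary objective of Buchbinder and Feldman (2024a). Their local search exchanges one element at a time. With MatGreedy we can find large exchanges, and a constant number of them suffices.

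**Theorem 4.** For every constant $\varepsilon>0$, monotone submodular maximization subject to a matroid constraint has a deterministic $(e/(e-1)+\varepsilon)$-approximation algorithm with $2^{O((\log\log n)^3)}$ rounds and $n^{5+o(1)}$ value and rank queries.

*Proof.* We may assume $f(\emptyset)=0$. Let $O$ be optimal, and set $q=\lceil1/\varepsilon\rceil$, $\gamma=1+1/q$ and $M=12q^2$. Extend the matroid to $\mathcal N\times[q]$ by making the copies of each element parallel.

For $J\subseteq[q]$, let $\pi_J(S)$ be the set of elements that have a copy in $S$ with index in $J$. Let $a_i(S)$ be the average of $f(\pi_J(S))$ over the sets $J$ of size $i$. Define the polymatroid
$$g(S)=\sum_{i=1}^q\frac{\gamma^{i-1}}i\,a_i(S).$$
On independent sets, $g\le2q\,\mathrm{OPT}$.

We maintain a base $S$, with layers $S_j=S\cap(\mathcal N\times\{j\})$. Order each layer. For $x\in S_j$, let $w(x)$ be its $g$-marginal with respect to $S\setminus S_j$ and the earlier elements of $S_j$. Writing $a_i=a_i(S)$, we have
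$$w(S)=\sum_{i=1}^q\gamma^{i-1}(a_i-a_{i-1}),\qquad\frac1q\sum_{j=1}^qg(O\times\{j\}\mid S)\ge\frac1q\sum_{i=1}^q\gamma^{i-1}(\mathrm{OPT}-a_i).$$
The second right-hand side minus the first telescopes to $(\gamma^q-1)\mathrm{OPT}-\gamma^qa_q$.

Call $S$ *poor* if $a_q<(1-\gamma^{-q}-\varepsilon)\mathrm{OPT}$. Since $\gamma^q\ge2$, a poor base admits an independent set $T$ with
$$g(T\mid S)\ge w(S)+2\varepsilon\mathrm{OPT}.\tag{8}$$

One iteration works as follows. Make $M$ further parallel copies of every element of $\mathcal N\times[q]$, so that a set of copies is a tuple $(A_1,\dots,A_M)$. Run MatGreedy with $\delta=1/M$ on the polymatroid $\sum_kg(A_k\mid S)$. This gives disjoint sets $A_k$ whose union $A$ is independent. Delete from them the elements of $S$, which contribute nothing. For $x\in A_k$, let $w(x)$ be its $g$-marginal with respect to $S$ and the earlier elements of $A_k$. Thus $w(A)=\sum_kg(A_k\mid S)$.

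For every pair $(j,k)$, compute a base $S'$ of maximum weight subject to $S\setminus S_j\subseteq S'\subseteq S\cup A_k$. After sorting by weight, this takes one round of rank queries on prefixes. Move to the heaviest of these bases. The removed elements lie in one layer and the added elements lie in one $A_k$, so submodularity gives
$$g(S')\ge g(S)+w(S')-w(S).\tag{9}$$

Suppose that $S$ is poor. Some $k$ has $g(A_k\mid S)\le w(A)/M$. Lemma 4, applied to the $k$-th copy of $T$, gives
$$g(T\mid S)\le g(A_k\mid S)+g(T\mid S\cup A_k)\le(1+6/M)\,w(A).$$
Since $g(T\mid S)\le2q\,\mathrm{OPT}$, inequality (8) implies $w(A)\ge w(S)+\varepsilon\mathrm{OPT}$.

The maximum weight of an independent subset of a set is a submodular function of that set. Hence, for some $k$, the set $S\cup A_k$ contains a base of weight at least $w(S)+\varepsilon\mathrm{OPT}/M$. Apply Lemma 3 to this base and the layers of $S$. The $q$ resulting exchanges have total gain at least $\varepsilon\mathrm{OPT}/M$, and each is admissible for a pair $(j,k)$. By (9), the iteration increases $g$ by at least $\varepsilon\mathrm{OPT}/(qM)$.

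Therefore a base that is not poor appears within $2q^2M/\varepsilon+1$ iterations. We return the best set $\pi_{[q]}(S)$ encountered. It is independent and has value at least $(1-\gamma^{-q}-\varepsilon)\mathrm{OPT}=(1-1/e-O(\varepsilon))\mathrm{OPT}$.

The ground sets have $O_\varepsilon(n)$ elements, and each auxiliary value costs $O_\varepsilon(1)$ queries. The complexity bounds follow from Lemma 4 and Theorem 1. ∎

## 5 Conclusions

Polynomially many value queries suffice to reach the optimal factor for monotone objectives deterministically in $2^{O((\log\log n)^3)}$ rounds, under both knapsack and matroid constraints. The same bound holds for the factor $e+\varepsilon$ for non-monotone objectives under a knapsack constraint.

A gap to the lower bound of $\Omega(\log n/\log\log n)$ remains. Our recursion loses at least a polylogarithmic factor at each of its $O(\log\log n)$ levels, and we leave open whether polylogarithmic adaptivity is possible deterministically with polynomially many queries. We also leave open whether our query bounds can be made nearly linear.
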